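\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Occupancy processes at period doubling]{Normal approximation at the period-doubling transition of occupancy processes in five or more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite-range occupancy processes on $\Z^d$ whose deterministic model has a supercritical period-doubling bifurcation. For every $d\ge5$ and a fixed, sufficiently large number of nodes per site, we prove that the exponentially ergodic phase ends at a Gaussian critical point. There the stationary law is unique and is approached at rate $t^{-1/2}$, the mean follows an Allen--Cahn equation with renormalised coefficients, and the stationary fluctuations converge to the additive stochastic heat equation. No reversibility, monotonicity or spin-flip symmetry is assumed. As a consequence, the same critical behaviour holds for a class of noisy majority rules, as predicted by Grinstein, Jayaprakash and He.
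\end{abstract}

\maketitle

\section{Introduction}

An occupancy process is a Markov chain on binary configurations whose nodes are updated simultaneously and, given the present state, independently. Such chains are usually analysed through a deterministic recursion for the occupancy probabilities and a Gaussian process for the fluctuations around it. Barbour, McVinish and Pollett \cite{BMP} and Hodgkinson, McVinish and Pollett \cite{HMP} justified these approximations as individual interactions become weak. The error bounds grow exponentially in time. The long-term result \cite[Corollary 3]{HMP} requires a contracting equilibrium, and reaches times logarithmic in the number of nodes. As the discussion of the Domany--Kinzel automaton in \cite{HMP} shows, it is much less clear what the approximations say about a system of fixed range, and especially about its phase transitions.

We consider the transition most characteristic of discrete time, at which an equilibrium gives way to oscillations of period two. Grinstein, Jayaprakash and He \cite{GJH} argued in 1985 that continuous transitions of automata with spin-flip symmetry lie in the universality class of the kinetic Ising model, even without detailed balance. The same has been proposed for period doubling, where a shift by one time step plays the role of the spin flip; see \cite{BGHJM}, and \cite{NMH} for noisy ecological populations. Numerical tests have led to differing conclusions \cite{MCM,NMH,Tak}. Above four dimensions the prediction is that both approximations become exact on large scales, once their coefficients are renormalised. We prove this at the critical point.

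Place $N$ nodes at each site of $\Z^d$, and let $\bar X_t(x)$ be the fraction of those at $x$ that are occupied at time $t$. Given $X_t$, each node at $x$ is occupied at time $t+1$, independently of all others, with probability
\begin{equation}\label{eq:model}
f_\beta\big((K\bar X_t)(x)\big),\qquad (Ku)(x)=\sum_y K(x-y)u(y).
\end{equation}
Here $K$ is a finitely supported probability distribution, invariant under permutations and reflections of the coordinates, which charges $0$ and its nearest neighbours. Put $D_0=(2d)^{-1}\sum_x|x|^2K(x)$. The deterministic model is $u_{t+1}=f_\beta(Ku_t)$. We make two assumptions on the rule, for $\beta$ near some $\beta_0$.
\begin{enumerate}
\item[(I)] Nodes perceive the local density with a Gaussian error: $f_\beta(u)=\E\psi_\beta(u+\nu z)$, with $\nu>0$ and $z$ standard normal. The functions $\psi_\beta$ take values in a compact subset of $(0,1)$, and they and all their $u$-derivatives are bounded and jointly continuous in $(\beta,u)$.
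\item[(II)] At $\beta_0$ the iterates $f^t([0,1])$ shrink to a point $u_*$, at which
\[
f'(u_*)=-1,\qquad g_0:=\tfrac16f'''(u_*)+\tfrac14f''(u_*)^2>0.
\]
If $u_*(\beta)$ is the continuation of this fixed point, then $\mu(\beta):=-f_\beta'(u_*(\beta))-1$ is strictly increasing.
\end{enumerate}
Since $\nu$ may be arbitrarily small, rules satisfying (I) are dense among smooth rules. Assumption (II) describes a nondegenerate supercritical period doubling of a globally attracting equilibrium.

Call the process \emph{exponentially ergodic} if, on each finite set of nodes, its law converges to a stationary law exponentially fast and uniformly in $X_0$.

\begin{theorem}\label{thm:main}
Let $d\ge5$ and assume {\rm(I)} and {\rm(II)}. There are $\beta_1<\beta_0$ and $N_0$ such that, for each fixed $N\ge N_0$, there exist $\beta_c>\beta_1$ and $c,D,g,\sigma>0$ with the following properties.
\begin{enumerate}
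\item[(a)] The process is exponentially ergodic for every $\beta\in[\beta_1,\beta_c)$.
\item[(b)] At $\beta_c$ it converges from every initial state to a unique stationary law, and
\[
\sup_{X_0}|\E\bar X_t(0)-c|\sim(2gt)^{-1/2}\qquad\text{as }t\to\infty.
\]
\item[(c)] At $\beta_c$, for any initial states depending on $L\to\infty$, the functions
\[
a^L(t,x)=(-1)^{\lfloor L^2t\rfloor}L\,\big(\E\bar X_{\lfloor L^2t\rfloor}(\lfloor Lx\rfloor)-c\big)
\]
have subsequences converging locally uniformly on $(0,\infty)\times\R^d$. Every limit solves $\partial_ta=D\Delta a-ga^3$.
\item[(d)] For the stationary process at $\beta_c$ and $h\in C_c^\infty(\R^d)$, let
\[
\langle\zeta_t^L,h\rangle=(-1)^{\lfloor L^2t\rfloor}L^{-(d+2)/2}\sum_xh(x/L)\big(\bar X_{\lfloor L^2t\rfloor}(x)-c\big).
\]
As $L\to\infty$, the finite-dimensional distributions of $\zeta^L$ converge to those of the centred Gaussian process $\xi$ with
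\[
\operatorname{Cov}\big[\langle\xi_t,h\rangle,\langle\xi_{t'},h'\rangle\big]=\frac{\sigma^2}{2D}\big\langle h,(-\Delta)^{-1}e^{|t-t'|D\Delta}h'\big\rangle.
\]
\end{enumerate}
Moreover $(\beta_c,c,D,g)\to(\beta_0,u_*,D_0,g_0)$ as $N\to\infty$.
\end{theorem}

The limit in (d) is the stationary solution of $\partial_t\xi=D\Delta\xi+\sigma\dot W$, with $\dot W$ space-time white noise. At a fixed time it is a Gaussian free field. Thus there is no anomalous dimension, the dynamic exponent is $2$, and the order parameter decays with exponent $1/2$. These are the mean-field Ising values. Anomalous exponents are expected for $d=2,3$, and logarithmic corrections to (b) for $d=4$.

Suppose that $f_\beta(1-u)=1-f_\beta(u)$. Exchanging occupied and vacant nodes at odd times then turns the process with rule $f_\beta$ into the process with rule $1-f_\beta$. A unique stationary law must be invariant under the exchange, so we obtain the symmetric case considered in \cite{GJH}.

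\begin{corollary}\label{cor:sym}
Suppose that $f_\beta(1-u)=1-f_\beta(u)$ and that $1-f_\beta$ satisfies {\rm(I)} and {\rm(II)}, so that $f_\beta$ has a supercritical pitchfork bifurcation. Then the conclusions of Theorem~\ref{thm:main} hold for $f_\beta$, with $c=\frac12$ and without the factors $(-1)^{\lfloor L^2t\rfloor}$.
\end{corollary}

We do not prove that there is long-range order for $\beta>\beta_c$, and we do not determine exponents in the variable $\beta-\beta_c$.

For Gibbs measures, Gaussian critical behaviour in high dimensions has been established by correlation inequalities \cite{Aiz,Fro,ADC}, by the lace expansion \cite{Sak}, and by renormalisation \cite{GK,BBS,Park}. These methods start from a formula for the measure, and none is available here. For dynamics, Kac models have been shown to converge to the dynamical $\Phi^4$ equation when the range diverges with the scale of observation \cite{MW,GMW}. Critical stationary fluctuations of a reaction--diffusion process with accelerated stirring were identified in \cite{CLT}. In Theorem~\ref{thm:main} the range and the noise level are fixed, and the limit is taken at the exact critical point of one infinite system. We know of no published result of this kind for period doubling.

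The proof is an induction over time scales, on bounds that are uniform in the initial state. Its central observation is that two copies of the process, driven by the same noise, are close whenever their recent \emph{means} are close. This closes the evolution of the mean without any knowledge of the stationary law. Renormalising an evolution directly goes back to \cite{BKL}; see \cite{Kup} for stochastic equations. Controlling fluctuations through response functions and a Poincar\'e inequality is an idea from quantitative homogenisation \cite{GO}.

In \S\ref{sec:response} we pass to a smooth version of the process, state the induction hypothesis, and bound the dependence on the initial state. The renormalised deterministic approximation is derived in \S\ref{sec:quality}. In \S\ref{sec:long} we close the induction and prove Theorem~\ref{thm:main}. Examples follow in \S\ref{sec:examples}, and the appendix treats the deterministic model.

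\section{Dependence on the initial state}\label{sec:response}

\subsection{A smooth version of the process}
Put $\eps=N^{-1/2}$. We write $\partial$ for derivatives in the state $u\in\R^{\Z^d}$, with $\partial_x$ in the direction $e_x=\mathbf 1_{\{x\}}$. We write $\nabla_\omega$ for the gradient in the noise, measured in Euclidean norm, and $\nabla,\Delta$ for lattice differences and the lattice Laplacian.

\begin{lemma}\label{lem:smooth}
One can add to $\bar X_t(x)$ centred Gaussian errors of variance $O(\eps^2)$, i.i.d.\ in $x$ and independent of $X_t$, so that the resulting process has the law of a solution of
\begin{equation}\label{eq:rds}
U_t=\Phi(U_{t-1},\omega_t).
\end{equation}
Here the $\omega_t(x)$ are independent standard Gaussian vectors. The map $\Phi$ has finite range and commutes with translations, its law is invariant under the symmetries of the lattice, and it and its derivatives are continuous in $\beta$. For $1\le r\le4$ and $0\le i\le4$, each coordinate of $\Phi$ satisfies
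\begin{equation}\label{eq:Phi}
|\partial^r\Phi|\le C,\qquad|\nabla_\omega\partial^i\Phi|\le C\eps,\qquad\big|\partial^i\{\E\Phi(u,\omega)-f_\beta(Ku)\}\big|\le C\eps,
\end{equation}
and, for a fixed unit vector $\mathbf n$,
\begin{equation}\label{eq:nondeg}
\textstyle\sum_z\mathbf n\cdot\nabla_{\omega(z)}\Phi\ge\eps/C.
\end{equation}
The conditional law of $X_{t+1}$ on a finite set, given $U_t$, is a Lipschitz function of finitely many coordinates of $U_t$.
\end{lemma}

\begin{proof}
Let $K$ charge $m$ sites. Give node $i$ at $y$ an independent $\mathcal N(0,\nu_1^2)$ error $z_{x;y,i}$ for each $x$ with $K(y-x)>0$, where $\nu_1^2\sum K^2=\nu^2$. Occupy the node with probability
\[
p_{y,i}=\psi_\beta\Big(\sum_xK(y-x)\{\bar X_t(x)+z_{x;y,i}\}\Big).
\]
This realises \eqref{eq:model}. Split the $mN$ errors attached to $x$ into their average $\bar z_x$ and the residuals, which are independent of $\bar z_x$. Put $U_t(x)=\bar X_t(x)+\bar z_x$. Then $p_{y,i}$ is a function of $U_t$ and the residuals. Given these, $U_{t+1}(y)$ is distributed as an average of $N$ independent variables with laws $\mathrm{Bernoulli}(p_{y,i})*\mathcal N(0,\nu_2^2)$, where $\nu_2^2=\nu_1^2/m$.

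Let $G(p,\cdot)$ be the increasing map sending $\mathcal N(0,1)$ to this law. We take
\[
\Phi(u,\omega)(y)=N^{-1}\sum_iG(p_{y,i},z'_{y,i}),
\]
with fresh standard normal variables $z'_{y,i}$. All derivatives of $G$ of positive order are bounded, and its derivative in the second argument is bounded below. To see this, let $\mathsf N$ be the normal distribution function. On $w\le0$ the mixture has distribution function $\mathsf N(w/\nu_2)e^{H(p,w)}$, where $H$ and all its derivatives are bounded. By the expansion of Mills' ratio, the inverse of $G(p,\cdot)$ differs from $w/\nu_2$ by a term that is $O(1/|w|)$ with all its derivatives as $w\to-\infty$. The other tail is symmetric.

Each summand in $\Phi$ depends on its own noise coordinates, up to the orthogonal projection that forms the residuals. The projection changes the variance of the perception error by $O(1/N)$. This gives \eqref{eq:Phi}. For \eqref{eq:nondeg}, let $\mathbf n$ have entries $N^{-1/2}$ in the coordinates $z'$.
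\end{proof}

\subsection{The induction hypothesis}
All solutions of \eqref{eq:rds} are driven by the same noise $(\omega_t)_{t\in\Z}$, with filtration $\F_t$. The \emph{age} of a solution is the time since it started. Let $U_t(u)$ start from $u$ at time $0$, and put $M_t(u)=\E U_t(u)$. Define
\[
q_t(x)=t^{-d/2}e^{-|x|/\sqrt t},\qquad\text{so that}\qquad q_s*q_t\le Cq_{s+t}.
\]
In bounds of this kind, time $0$ is read as time $1$. A \emph{shift} is a pair $\alpha=(j,y)$ with $j\ge0$ even and $y\in\Z^d$. Put $|\alpha|=\sqrt j+|y|$ and
\[
\Omega_t(\alpha)=\sup_u|M_{t+j}(u)(y)-M_t(u)(0)|.
\]
By the Markov property, $\Omega_t(\alpha)$ is nonincreasing in $t$.

Set $\delta=1/700$. We choose $\kappa>0$ small depending only on $d$, and put $\theta=\kappa^2$ and $p=8d/\theta$. We then choose a large constant $A$, a large initial scale, and a small $\eps$, in that order. Constants in the exponents $O(\kappa)$ and $O(\theta)$ depend only on $d$. Other implied constants may depend on $\kappa$ and $A$, but never on the scale, on $\eps$ or on $\beta$. Starred constants do not depend on $A$.

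Hypothesis $\mathbf H(T)$ states that, for $1\le t\le T$ and all $u,u',v,x$,
\begin{align}
|\partial_xM_t(u)(0)|&\le Aq_t(x),\tag{H1}\\
|\partial^2M_t(u)[e_x,v](0)|&\le At^{1/2+\kappa}q_t(x)\sup_we^{-|w|/(2\sqrt t)}|v(w)|,\tag{H2}\\
|M_t(u)(0)-M_t(u')(0)|&\le At^{-1/2},\tag{H3}\\
\Omega_t(\alpha)&\le At^{-1/2-4\kappa}\quad\text{if }|\alpha|\le t^{1/2-5\kappa},\ t+j\le T.\tag{H4}
\end{align}
By (H3), the means of all solutions of age at least $t$ lie in one interval of length $At^{-1/2}$. We also fix a constant state $u^\circ\ne u_*$ close to $u_*$. At certain times $t$ we shall need
\begin{equation}
|M_t(u^\circ)-M_{t+1}(u^\circ)|\ge A^{-1}t^{-1/2}.\tag{H5}
\end{equation}

Assume $\mathbf H(T)$ for the rest of this section. For $p'\ge p/4$, a maximum over $O(t^d)$ sites satisfies
\begin{equation}\label{eq:max}
\big\|\max_w|V(w)|\big\|_{p'}\lesssim t^{\theta/2}\max_w\|V(w)\|_{p'}.
\end{equation}
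Since the range is finite, this lets us insert random directions into bounds stated for bounded ones. We do so without further comment.

Define $\Gamma_j(u,\omega)=\nabla_\omega[M_{j-1}(\Phi(u,\omega))(0)]$. For a solution $U$, the gradient of $\E[U_t(0)\mid\F_{t-j+1}]$ in $\omega_{t-j+1}$ is $\Gamma_j(U_{t-j},\omega_{t-j+1})$. Let $W$ be a linear combination of solutions, or a derivative of one in its initial state. Let $\Gamma_j^W$ be the same combination or derivative of these gradients. Burkholder's inequality, and the Gaussian Poincar\'e inequality $\|F-\E F\|_{p'}\le C_{p'}\|\nabla F\|_{p'}$ of \cite{Pis}, give
\begin{equation}\label{eq:mart}
\big\|W_t(0)-\E[W_t(0)\mid\F_{t-J}]\big\|_{p'}^2\lesssim\sum_{j=1}^J\|\Gamma_j^W\|_{p'}^2,\qquad p'\in\{p/2,p\}.
\end{equation}
By (H1), (H2) and \eqref{eq:Phi}, for $j\le T$ and wherever the derivative is evaluated,
\begin{equation}\label{eq:gamma}
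\|\partial\Gamma_j[V]\|_{p'}\lesssim\eps j^{-5/8}\max_{|w|\lesssim j}e^{-|w|/(2\sqrt j)}\|V(w)\|_{p'}.
\end{equation}
Here we used $j^{1/2+\kappa+\theta}\|q_j\|_{\ell^2}\lesssim j^{-5/8}$. This sequence is square summable, which is the essential use of $d\ge5$.

\subsection{From means to moments}

\begin{lemma}\label{lem:response}
For $t\le10T$, $1\le r\le4$ and $\|v_i\|_\infty\le1$,
\begin{equation}\label{eq:resp}
\|\partial^rU_t(u)[e_x,v_2,\dots,v_r](0)\|_{p/r}\lesssim t^{(r-1)/2+\kappa_r}q_t(x),
\end{equation}
where $\kappa_1=\theta$ and $\kappa_r=O(\kappa)$. For every $\lambda$, the left side is also at most
\begin{equation}\label{eq:tail}
C_\lambda t^{C}e^{-\lambda|x|/\sqrt t},\qquad\text{with $C$ independent of $\lambda$.}
\end{equation}
\end{lemma}

Put $R_t=\theta\sqrt t\log(t+1)$. By \eqref{eq:tail} and symmetry in the directions, inputs from sites beyond $R_t$ contribute less than any fixed power of $1/t$, even after weighting by $e^{2|x|/\sqrt t}$. Within $R_t$ we have $t^{-d/2}\lesssim t^\theta q_t$. We refer to these two facts as \emph{truncation}.

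\begin{proof}
\emph{First derivative.} Let $Y_1(t)$ be the least constant such that
\[
\|\partial_xU_s(0)\|_p\le Y_1(t)s^{-d/2}e^{-|x|/(4\sqrt s)}
\]
for all $u,x$ and $s\le t$. For $2\le t\le T$, take $W=\partial_xU$ and $s_0=\lfloor t^{1-\kappa}\rfloor$. Bound $\E[W_t(0)\mid\F_{s_0}]$ by (H1), and the remainder by \eqref{eq:mart} and \eqref{eq:gamma}. Since
\begin{equation}\label{eq:sum}
\sum_{j\le t-s_0}j^{-5/4}\Big(\frac t{t-j}\Big)^d\lesssim1+t^{-1/4+d\kappa}\lesssim1,
\end{equation}
we obtain $Y_1(t)\le CY_1(t^{1-\kappa})+C\eps Y_1(t)$. Hence $Y_1(t)\lesssim(\log2t)^C$. Splitting time into $m$ nearly equal pieces multiplies the exponential rate by a factor of order $\sqrt m$, at the cost of further logarithms. Thus, for every $\lambda$ and $t\le10T$,
\[
\|\partial_xU_t(0)\|_p\le C_\lambda t^{\theta-d/2}e^{-\lambda|x|/\sqrt t}.
\]

\emph{Third and fourth derivatives.} Cut $[0,t]$ at times $t_i$, and let $U_{s,s'}$ be the random map from time $s$ to time $s'$. For $r\ge2$ the chain rule gives
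\begin{equation}\label{eq:chain}
\partial^rU_t=\sum_i\partial U_{t_{i+1},t}\sum_{|\pi|\ge2}\partial^{|\pi|}U_{t_i,t_{i+1}}\big[\partial^{I}U_{t_i}:I\in\pi\big],
\end{equation}
where $\pi$ runs over partitions of the $r$ directions. We estimate each term by conditioning at times $t_{i+1}$ and $t_i$, using Minkowski's inequality in the direction that contains $e_x$ and H\"older's inequality for the product. With pieces of length one, induction on $r$ gives \eqref{eq:tail}.

Let $B_r(t)\ge1$ be the least constant for which the left side of \eqref{eq:resp} at each time $s\le t$ is at most $B_r(t)s^{(r-1)/2}q_s(x)$. Use $n\lesssim t^\kappa$ pieces of length at most $b=\lfloor t^{1-\kappa}\rfloor$. For $r\ge3$ we have $nb^{(r-1)/2}\lesssim t^{(r-1)/2}$. Separating the partition into singletons from the others therefore gives
\[
B_r(t)\lesssim t^{O(\theta)}\Big\{B_r(t^{1-\kappa})+t^\kappa\max_{2\le r'<r}B_{r'}(t)^{r-1}\Big\},\qquad r=3,4.
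\]
Iterating, and using $\theta/\kappa=\kappa$, we find
\begin{equation}\label{eq:B3}
B_3(t)\lesssim t^{O(\kappa)}B_2(t)^2,\qquad B_4(t)\lesssim t^{O(\kappa)}B_2(t)^6.
\end{equation}

\emph{Second derivative.} Let $W=\partial^2U[e_x,v]$. Let $Y_2(t)\ge1$ be the least bound on $s^{(d-1)/2}\|W_s(0)\|_{p/2}$ over $s\le t$, $u$, $x$ and $\|v\|_\infty\le1$. By truncation, $B_2(t)\lesssim t^\theta Y_2(t)$. With $s_0$ as before, (H1) and (H2) give
\[
t^{(d-1)/2}\|\E[W_t(0)\mid\F_{s_0}]\|_{p/2}\lesssim t^{\theta-\kappa/2}Y_2(s_0)+t^{2\kappa}.
\]
In \eqref{eq:mart} we have
\[
\Gamma_j^W=\partial\Gamma_j[W_{t-j}]+\partial^2\Gamma_j\big[\partial_xU_{t-j},\partial U_{t-j}[v]\big].
\]
The first term is handled by \eqref{eq:gamma} and \eqref{eq:sum}. On bounded directions, $\partial^2\Gamma_j$ has norm $\lesssim\eps j^{-1/4}\max_{r\le3}B_r(j-1)$. By \eqref{eq:B3}, the second term therefore contributes $\lesssim\eps t^{1/4-d/2+O(\kappa)}Y_2(t-1)^2$. Altogether,
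\[
t^{(d-1)/2}\|W_t(0)\|_{p/2}\lesssim t^{2\kappa}+(t^{\theta-\kappa/2}+\eps)Y_2(t-1)+\eps t^{-1/5}Y_2(t-1)^2.
\]
For bounded $t$, $Y_2(t)$ is bounded by \eqref{eq:Phi}. Induction gives $Y_2(t)\lesssim t^{2\kappa}$ for $t\le T$, once $\eps$ is small. Finally, \eqref{eq:chain} with boundedly many pieces extends the bounds to $10T$.
\end{proof}

From now on solutions have age at most $10T$. They start either from a deterministic state, or from $\lambda_1U^1+\lambda_2U^2$, where $U^1,U^2$ are solutions of the first kind and $\lambda_1,\lambda_2$ are deterministic fields of size $O(1)$. Part (c) of the next lemma is the central observation mentioned in the introduction.

\begin{lemma}\label{lem:sync}
Let $s\le T$.
\begin{enumerate}
\item[(a)] Every solution satisfies $\|M_s(U_t)(y)-\E M_s(U_t)(y)\|_p\lesssim s^{-2/3}$.
\item[(b)] Two solutions of age at least $s$ satisfy $\|U_t(y)-U'_t(y)\|_p\lesssim s^{-1/2}$.
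\item[(c)] Let $W=\sum_{i=1}^3\lambda_iU^i$, where the constants $\lambda_i=O(1)$ sum to zero and each $U^i$ has age at least $s$ at time $t$. Then
\[
\|W_t(y)\|_{p/2}\le2\max|\E W_{t-j}(w)|+Cs^{-1/2-1/80},
\]
the maximum being over even $j\in[0,s^{1/8}]$ and $|w-y|\le s^{1/8}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $s$ is large. By (H1) and Lemma~\ref{lem:response}, the gradient of $M_s(U_t)(y)$ in $\omega_{t-j}(z)$ has $L^p$ norm $\lesssim j^{2\theta}q_{s+j}(z-y)$. The squares sum to $O(s^{-3/2+4\theta})$, and the Poincar\'e inequality gives (a).

For (b), by conditioning we may start both solutions at time $0$ and take $t=s$. Let $\chi(s)$ be the largest such norm. Apply \eqref{eq:mart} with $J=\lfloor s/2\rfloor$, and bound the conditional expectation by (H3). This gives $\chi(s)\le Cs^{-1/2}+C\eps\max_{s/2\le s'<s}\chi(s')$, and (b) follows by induction.

For (c), use the same $J$ and put $\ell=s^{1/10}$. By (a), $\E[W_t(y)\mid\F_{t-J}]$ is within $O(s^{-2/3})$ of $\E W_t(y)$. By (b) and \eqref{eq:gamma}, the lags $j>\ell$ contribute $O(\ell^{-1/8}s^{-1/2})$. For $j\le\ell$, expanding about $U^1$ gives
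\[
\Gamma_j^W=\partial\Gamma_j[W_{t-j}]+O(s^{-1})\quad\text{in }L^{p/2}.
\]
Consequently,
\[
\|W_t(y)\|_{p/2}\le|\E W_t(y)|+C\eps\max_{1\le j\le\ell,\ |w-y|\lesssim\ell}\|W_{t-j}(w)\|_{p/2}+Cs^{-1/2-1/80}.
\]
The same expansion of $\Phi$ bounds the norm at an odd lag by $C$ times the neighbouring norms one step earlier, plus $O(s^{-1})$. So the maximum can be restricted to even lags $j\le\ell+1$, with coefficient at most $1/4$. Iterate $\lceil\log s\rceil$ times.
\end{proof}

\section{Quality of the renormalised approximation}\label{sec:quality}

Put $\tau_k=2^k$ and $T_k=\tau_k^{161/160}$. In this section $k$ is large, $\tau=\tau_k$ and $T=T_k$. We assume $\mathbf H(T)$, and (H5) at times $\tau$ and $2\tau$. Write
\[
n=T/\tau=T^{1/161},\qquad\rho=\tau^{-1/2-1/80}=T^{-1/2}n^{-3/2}.
\]

At each time $t$, let $U^-$ and $U^+$ be the solutions from $u^\circ$ of ages $\tau$ and $\tau+1$, and let $m^\pm$ be their means. Define
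\[
c_k=\frac{m^-+m^+}2,\qquad\Lambda_t[v]=U_t^-+\frac{v-m^-}{m^+-m^-}\,(U_t^+-U_t^-),
\]
with products taken site by site. The random field $\Lambda_t[v]$ has mean $v$, and serves as a local equilibrium with that profile. By (H5) and Lemma~\ref{lem:sync}(b), its slope in $v$ is bounded in $L^p$. The effective evolution over time $\tau$ is
\[
\M(v)=\E M_\tau(\Lambda_0[c_k+v])-c_k.
\]
It maps constants to constants. Denoting derivatives along constants by primes, define the renormalised coefficients by
\[
\M'(0)=1+\tau\mu_k,\qquad\M'''(0)=-6\tau g_k,\qquad\sum_x|x|^2\partial_x\M(0)(0)=2d\tau D_k.
\]
Call level $k$ \emph{admissible} if
\begin{equation}\label{eq:adm}
-T_k^{\theta-1}\le\mu_k\le T_k^{-1-\delta/2}.
\end{equation}

Assume this, and assume that $D_k/D_0$ and $g_k/g_0$ lie in $[\frac12,\frac32]$. Let
\[
K_k=\Big(1-\frac{D_k}{2D_0}\Big)\mathrm{Id}+\frac{D_k}{2D_0}K^2,\qquad P(v)=D_k\Delta v+\mu_kv-g_kv^3,
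\]
and let $S_s$ be the $s$-th iterate of $v\mapsto K_k(v+\mu_kv-g_kv^3)$. This is the renormalised deterministic model. For $|v|\lesssim T^{-1/2}$, $s\le4T$, $0\le i\le3$ and $1\le r\le3$, the appendix gives
\begin{equation}\label{eq:S}
\begin{gathered}
|S_sv|\le C_*s^{-1/2},\qquad|\nabla^iS_sv|\lesssim T^{-1/2}s^{-i/2},\\
0\le\partial S_s\le(1+\mu_k)^sK_k^s,\qquad\|\partial^rS_s\|\lesssim T^{(r-1)/2}.
\end{gathered}
\end{equation}
The last norm is the operator norm on bounded directions.

\begin{proposition}\label{prop:approx}
Under these assumptions,
\begin{equation}\label{eq:drift}
T^{1/2}|c_{k+1}-c_k|+T|\mu_{k+1}-\mu_k|+|g_{k+1}-g_k|+|D_{k+1}-D_k|\lesssim T^{-\delta}.
\end{equation}
Moreover, for every $u$, the amplitude $a_t(u)=(-1)^t(M_t(u)-c_k)$ satisfies
\begin{equation}\label{eq:approx}
\|a_{t+s}-S_sa_t\|_\infty\lesssim T^{-1/2-\delta},\qquad T/20\le t\le t+s\le4T.
\end{equation}
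\end{proposition}

We need three lemmas. The first improves the weak regularity (H4) to a bound whose saving does not depend on $\kappa$.

\begin{lemma}\label{lem:reg}
For $t\le10T$ and every shift $\alpha$,
\[
\Omega_t(\alpha)\lesssim t^{-1+5\kappa}|\alpha|+t^{-1/2-1/80}.
\]
\end{lemma}

\begin{proof}
By monotonicity we may assume that $t$ is large and at most $T/2$. Let $\alpha=(j,y)\ne0$, $m=\lceil1/\kappa\rceil$, $t'=\lfloor t/(4m)\rfloor$ and $l=\lfloor(t')^{1/2-5\kappa}/|\alpha|\rfloor$. If $l=0$, use (H3). Otherwise, for $i\le l$, consider
\[
\Theta_i(u)=M_{t'+ij}(u)(iy)-M_{t'}(u)(0).
\]
It is $O(t^{-1/2-4\kappa})$ by (H4), and its second derivative is $O(t^{1/2+\kappa})$ by (H2). Landau's inequality $\|F'\|_\infty^2\le4\|F\|_\infty\|F''\|_\infty$, applied on lines, shows that $\|\partial\Theta_i\|\lesssim t^{-3\kappa/2}$.

Let $U=U(u)$. Let $U'$ start at time $-j$ from the translate of $u$ for which $\E U'_s(w)=\E U_{s+j}(w+y)$, and put $\gamma(s,w)=\E[U'_s(w)-U_s(w)]$. For $s\in[t/2,t]$ and $z=(s+t',0)$, Lemma~\ref{lem:sync}(c) gives
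\[
|\gamma(z+i\alpha)-\gamma(z)|=|\E[\Theta_i(U_s')-\Theta_i(U_s)]|\lesssim t^{-\kappa}\big\{\Omega_{s-t'}(\alpha)+t^{-1/2-1/80}\big\}.
\]
On the other hand, $\sum_{0\le i<l}\gamma(z+i\alpha)$ telescopes, and is $O(t^{-1/2})$ by (H3). Hence
\[
\Omega_{s+t'}(\alpha)\lesssim t^{-1/2}/l+t^{-1/2-1/80}+t^{-\kappa}\Omega_{s-t'}(\alpha).
\]
Iterating $m$ times proves the lemma.
\end{proof}

\begin{lemma}\label{lem:local}
The following hold in $L^2$, uniformly in the site. Every solution of age at least $\tau$ satisfies
\begin{equation}\label{eq:local}
U_t=\Lambda_t[\E U_t]+O(\rho),\qquad\E U_t+\E U_{t+1}=2c_k+O(\rho).
\end{equation}
For constants $|b|\lesssim\tau^{-1/2}$, we have $\M(-b)=-\M(b)+O(\rho)$.
\end{lemma}

\begin{proof}
Fix $(t,y)$, and choose $\lambda$ so that $W=U-(1-\lambda)U^--\lambda U^+$ has mean zero there. By (H3) and (H5), $\lambda=O(1)$. Lemma~\ref{lem:reg} shows that the maximum in Lemma~\ref{lem:sync}(c), with $s=\tau$, is $O(\rho)$. This proves the first formula.

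One step later, $U^-$ and $U^+$ have means $m^+$ and $m^-+O(\rho)$, by Lemma~\ref{lem:reg}, and the first formula applies to both. By Lemma~\ref{lem:sync}(b), $\Phi$ commutes with bounded affine combinations of $U^\pm$ up to $O(1/\tau)$. Hence
\begin{equation}\label{eq:flip}
\Phi(\Lambda_t[c_k+b],\omega_{t+1})=\Lambda_{t+1}[c_k-b]+O(\rho).
\end{equation}
Within the range of $\Phi$, the profile $\E U_t$ is constant up to $O(\rho)$. So \eqref{eq:flip} gives the second formula.

Finally, compute the mean after $\tau+1$ steps from $\Lambda_0[c_k+b]$ in two ways. By \eqref{eq:flip} and (H1) it is $c_k+\M(-b)+O(\rho)$. By \eqref{eq:local} it is $c_k-\M(b)+O(\rho)$.
\end{proof}

Thus the effective evolution is approximately odd, although the rule itself has no symmetry.

\begin{lemma}\label{lem:taylor}
If $\tau\le s\le4T$ and $|\nabla^iv|\lesssim T^{-1/2}s^{-i/2}$ for $0\le i\le3$, then
\[
\M(v)=v+\tau P(v)+O\big(T^{-1/2+O(\kappa)}(\tau/s)^{3/2}\big).
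\]
\end{lemma}

\begin{proof}
We evaluate at the origin and put $b=v(0)$. Lemma~\ref{lem:response} gives $\|\partial^r\M\|\lesssim\tau^{(r-1)/2+O(\kappa)}$ for $r\le4$. By approximate oddness and Taylor's theorem,
\[
\M(b)=b+\tau(\mu_kb-g_kb^3)+O(\rho+\tau^{3/2+O(\kappa)}T^{-2}).
\]
This error is of the required size. Next let $\ell_b(x)=\partial_x\M(b)(0)$. By (H2) and $|v(x)-b|\lesssim T^{-1/2}|x|/\sqrt s$,
\[
\M(v)(0)-\M(b)=\sum_x\ell_b(x)(v(x)-b)+O\big(\tau^{1/2+O(\kappa)}T^{-1}\tau/s\big).
\]
The kernel $\ell_b$ is invariant under the lattice symmetries and is $O(q_\tau)$. The sum therefore equals
\[
\frac{\Delta v(0)}{2d}\sum_x|x|^2\ell_b(x)+O\big(T^{-1/2}(\tau/s)^{3/2}\big).
\]
Since $|\ell_b-\ell_0|\lesssim|b|\tau^{1/2+O(\kappa)}q_\tau$, we may replace $\ell_b$ by $\ell_0$.
\end{proof}

Lemmas~\ref{lem:local} and~\ref{lem:taylor} do not use admissibility. They hold equally for the objects $\widetilde\Lambda,\widetilde\M,\widetilde P$ of level $k+1$, which are defined with $2\tau$ in place of $\tau$.

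\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Apply \eqref{eq:local} to the two solutions that define $\widetilde\Lambda$. This gives $c_{k+1}=c_k+O(\rho)$, and $\widetilde\Lambda[w]=\Lambda[w]+O(\rho)$ for $|w-c_k|\lesssim\tau^{-1/2}$. Applying \eqref{eq:local} again after $\tau$ steps, and using (H1), we get
\[
\widetilde\M(v)=\M(\M(v))+O(\rho).
\]
Take for $v$ the profiles $T^{-1/2}$, $2T^{-1/2}$ and $T^{-1/2}(1-\cos(x_1/\sqrt T))$. Lemma~\ref{lem:taylor}, with $s=T$, applies to $v$ and to $v+\tau P(v)$. It yields
\[
\widetilde P(v)-P(v)=O(T^{-3/2+O(\kappa)}n^{-1/2}).
\]
Evaluating at the origin gives \eqref{eq:drift}.

For \eqref{eq:approx}, note that $|a_t|\lesssim T^{-1/2}$ by (H3) and \eqref{eq:local}. Lemma~\ref{lem:reg} and \eqref{eq:local} give, for $j$ of either parity,
\begin{equation}\label{eq:areg}
|a_{t+j}(x+y)-a_t(x)|\lesssim T^{-1+5\kappa}(\sqrt j+|y|)+\rho.
\end{equation}
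Put $b_s=S_s(M_t(u)-c_k)=(-1)^tS_sa_t$, and let $s_0\asymp Tn^{-1/2}$ be a multiple of $\tau$. For $s\le s_0$, \eqref{eq:areg} shows that both $a_{t+s}$ and $S_sa_t$ are within $O(T^{-1/2+5\kappa}n^{-1/4})$ of $a_t$.

For $s\ge s_0$, the bounds \eqref{eq:S} show that $b_{s+\tau}$ has the expansion in Lemma~\ref{lem:taylor} with $v=b_s$. Hence
\[
\|\M(b_s)-b_{s+\tau}\|_\infty\lesssim T^{-1/2+O(\kappa)}(\tau/s)^{3/2}.
\]
By \eqref{eq:local}, running $\Lambda_0[c_k+b_s]$ for $\tau$ steps gives $\Lambda_\tau[c_k+b_{s+\tau}]$, with an $L^2$ error of the same order.

Now let $s$ be a multiple of $\tau$, and consider
\[
\E M_{s-i\tau}(\Lambda_0[c_k+b_{i\tau}]),\qquad s_0\le i\tau\le s.
\]
By \eqref{eq:resp}, a change in the initial state is amplified by at most $O(T^\theta)$. So the first of these terms is within $O(T^{-1/2+O(\kappa)}n^{-1/4})$ of $M_{t+s}(u)$, and the last is $c_k+b_s$. The differences of consecutive terms sum to at most a constant times
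\[
T^{-1/2+O(\kappa)}\sum_{i\ge s_0/\tau}i^{-3/2}\lesssim T^{-1/2+O(\kappa)}n^{-1/4}.
\]
Other values of $s$ follow from \eqref{eq:areg} and \eqref{eq:S}. Since $n^{-1/4}=T^{-1/644}$, the proof is complete.
\end{proof}

\section{Long-term behaviour}\label{sec:long}

\subsection{Closing the induction}
Because \eqref{eq:approx} is uniform in $u$, it can be differentiated by interpolation.

\begin{lemma}\label{lem:link}
Under the assumptions of Proposition~\ref{prop:approx}, let $T_k<t\le T_{k+1}$ and $t/5\le\hat t\le t/3$. For $\|v\|_\infty\le1$,
\begin{align}
\partial_xa_t&=\partial S_{t-\hat t}(a_{\hat t})\,\partial_xa_{\hat t}+O\big(t^{-\delta/2}q_t(\cdot-x)\big),\label{eq:link1}\\
\partial^2a_t[e_x,v]&=\partial S_{t-\hat t}(a_{\hat t})\,\partial^2a_{\hat t}[e_x,v]+O\big(t^{1/2+O(\theta)}q_t(\cdot-x)\big).\label{eq:link2}
\end{align}
\end{lemma}

\begin{proof}
Write $S=S_{t-\hat t}$, choose an even $t_0\in[\hat t/3,\hat t/2]$, and put
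\[
\mathcal E(u)=a_{t-t_0}(u)(0)-S(a_{\hat t-t_0}(u))(0).
\]
Then $|\mathcal E|\lesssim t^{-1/2-\delta}$ by \eqref{eq:approx}, while $\|\partial^3\mathcal E\|\lesssim t^{1+O(\kappa)}$ by \eqref{eq:resp} and \eqref{eq:S}. The Landau--Kolmogorov inequality on lines, with polarisation, gives
\[
\|\partial\mathcal E\|\lesssim t^{-2\delta/3+O(\kappa)},\qquad\|\partial^2\mathcal E\|\lesssim t^{1/2-\delta/3+O(\kappa)}.
\]
Let $V=a_{\hat t-t_0}(U_{t_0}(u))$. Then $\E V=a_{\hat t}(u)$ and
\[
a_t(u)(0)=\E S(V)(0)+\E\,\mathcal E(U_{t_0}(u)).
\]
Differentiate this identity once and twice. By Lemma~\ref{lem:sync}(a) and \eqref{eq:S}, replacing $\partial S(V)$ by $\partial S(\E V)$ changes it by $O(t^{-1/6+\theta})$ in operator norm, in $L^p$. By \eqref{eq:resp}, the error in the first derivative is then $O(t^{-d/2-2\delta/3+O(\kappa)})$.

In the second derivative, the terms involving $\mathcal E$ or this replacement are $O(t^{1/2-d/2})$. The remaining term $\E\,\partial^2S(V)[\partial_xV,\partial V[v]]$ involves only first derivatives of $U$, and so is $O(t^{1/2-d/2+O(\theta)})$. Truncation converts these bounds into the stated ones.
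\end{proof}

Fix a large $k_0$, write $T_0=T_{k_0}$, and let
\[
I=\big\{\beta:\,-2T_0^{\theta-1}\le\mu(\beta)\le2T_0^{-1-\delta/2}\big\}.
\]
Lemma~\ref{lem:det} in the appendix verifies our hypotheses up to time $T_0$ for the deterministic model. By \eqref{eq:Phi}, on any fixed time interval $U_t$ and its first three derivatives converge in $L^p$ to their deterministic counterparts as $\eps\to0$, uniformly in $u$ and $\beta$. So, for small $\eps$ and $\beta\in I$, the conclusions of Lemma~\ref{lem:det} hold for \eqref{eq:rds}, with $2A_*$ in place of $A_*$.

\begin{proposition}\label{prop:induct}
If $\beta\in I$ and the levels $k_0,\dots,k$ are admissible, then $\mathbf H(T_{k+1})$ holds, and {\rm(H5)} holds for $t\le4\tau_k$.
\end{proposition}

\begin{proof}
We use induction on $k$. Summing \eqref{eq:drift} keeps $D_k$ and $g_k$ close to $D_0$ and $g_0$, so Proposition~\ref{prop:approx} applies at every level up to $k$. Let $T_0<t\le T_{k+1}$ and $\hat t=\lfloor t/4\rfloor$.

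Iterate \eqref{eq:link1} until the time falls to $T_0$ or below. By \eqref{eq:adm}, the factors $(1+\mu_i)^s$ in \eqref{eq:S} have product at most $2$. The heat kernel bound \eqref{eq:heat} then gives
\[
|\partial_xM_t(0)|\le C_*\big(A_*+CT_0^{-\delta/2}\big)q_t(x).
\]
This implies (H1) if $A$, and then $T_0$, are large. Iterating \eqref{eq:link2} in the same way bounds the second derivative by $Ct^{1/2+O(\theta)}q_t(x)$. Truncation extends this to the weighted directions in (H2), and $O(\theta)<\kappa$, so (H2) follows.

By \eqref{eq:approx} and \eqref{eq:S}, we have $|a_t|\le2C_*t^{-1/2}$, which gives (H3). Approximate both means in (H4) from a common earlier time. The same estimates bound their difference by
\[
Ct^{-1/2}\big(|y|/\sqrt t+jt^{\theta-1}+t^{-\delta}\big)\lesssim t^{-1/2-5\kappa},
\]
which gives (H4).

It remains to prove (H5). For a constant $B=O(1)$, the scalar recursion at level $i$ gives, when $t|\mu_i|\le1$,
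\begin{equation}\label{eq:scalar}
\sqrt t\,S_{t-\hat t}\big(B/\sqrt{\hat t}\big)=\frac{2B}{\sqrt{1+6g_iB^2}}\,\big(1+O(t|\mu_i|+1/t)\big).
\end{equation}
If $T_i\le4\tau_k$, then \eqref{eq:drift} gives $T_i|\mu_i|\lesssim T_i^{-\delta}+\tau_kT_k^{\theta-1}$, which is small. Likewise $t|\mu(\beta)|\le1$ for $t\le\min(T_0,4\tau_k)$, so (H5) holds at those times. Now
\[
B_t=\tfrac12\sqrt t\,|M_t(u^\circ)-M_{t+1}(u^\circ)|
\]
equals $\sqrt t\,|a_t(u^\circ)|+O(t^{-\delta})$, by \eqref{eq:local}. The map of $B$ in \eqref{eq:scalar} is increasing, and exceeds $3B/2$ at $B=1/(2A)$. Hence \eqref{eq:approx} carries the bound $B_{\hat t}\ge1/(2A)$ over to $B_t$.
\end{proof}

\subsection{The critical point}
Let $I^-$ be the set of $\beta\in I$ for which \eqref{eq:adm} first fails on the left, and $I^+$ the set for which it first fails on the right. They contain the left and right endpoints of $I$, respectively. By \eqref{eq:drift}, if $\mu_k$ lies at one end of the window \eqref{eq:adm}, then $\mu_{k+1}$ lies outside its window on the same side. Each $\mu_k$ is continuous in $\beta$, so $I^-$ and $I^+$ are disjoint and relatively open. Therefore
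\[
\beta_c=\inf(I\setminus I^-)
\]
belongs to neither set. Every level is admissible at $\beta_c$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
It suffices to find $t$ such that
\begin{equation}\label{eq:contract}
\sum_x\sup_u\E|\partial_xU_t(u)(0)|<1.
\end{equation}
Indeed, $\sup_y\E|U_s(y)-U_s'(y)|$ then decays exponentially, and Lemma~\ref{lem:smooth} transfers this to $X$.

Choose $\beta_1<\beta_0$ so close to $\beta_0$ that $f_\beta^t([0,1])$ shrinks to $u_*(\beta)$ for $\beta\in[\beta_1,\beta_0)$; see the appendix. On the compact set where $\beta\ge\beta_1$ and $\mu(\beta)\le-\frac12T_0^{\theta-1}$, the deterministic model satisfies \eqref{eq:contract} for some common $t$. So does \eqref{eq:rds} when $\eps$ is small. This covers $\beta$ to the left of $I$, and failure at level $k_0$.

Suppose instead that the first failure is at level $k+1$, on the left. Write $T=T_k$. Then $\mu_k\le-\frac14T^{\theta-1}$, so \eqref{eq:link1} and \eqref{eq:S} give $|\partial_xM_s(0)|\lesssim T^{-\delta/2}q_s(x)$ for $T<s\le2T$. Put $s_0=\lfloor T\rfloor$ and $\chi(t)=\sup_{u,x}\|\partial_xU_t(0)\|_p$. For $s_0\le t\le3T$ we have $\chi(t)\lesssim T^{\theta-d/2}$. Condition at time $s_0$ in \eqref{eq:mart}, and split the lags at $\ell=T^{1/10}$. For $T<t-s_0\le2T$ this gives
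\[
\chi(t)\le C\eps\max_{1\le j\le\ell}\chi(t-j)+CT^{\theta-d/2}\big(\ell^{-1/8}+T^{-\delta/2}\big).
\]
After $\lceil\log T\rceil$ iterations, $\chi(3s_0)\lesssim T^{\theta-d/2-\delta/2}$. Truncation gives \eqref{eq:contract}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c)]
At $\beta_c$, $\mathbf H(T)$ holds for all $T$. By Lemma~\ref{lem:sync}(b), solutions started in the distant past converge in $L^p$ to a stationary solution $\bar U$, which attracts all others. Lemma~\ref{lem:smooth} gives convergence of $X$ to a unique stationary law.

By \eqref{eq:drift}, the coefficients $c_k,D_k,g_k$ converge to limits $c,D,g$, and
\begin{equation}\label{eq:rates}
|c_k-c|\lesssim T_k^{-1/2-\delta},\qquad|\mu_k|\lesssim T_k^{-1-\delta}.
\end{equation}
In particular $\E\bar U=c$. Letting $k_0$ grow slowly with $N$ gives the last assertion of the theorem.

For deterministic $X_0$, the state $U_0$ is $\bar X_0$ plus independent Gaussian errors. By (H1) and the Poincar\'e inequality, $M_t(U_0)(y)$ has variance $O(t^{-d/2})$. So \eqref{eq:approx} also holds for $a_t=(-1)^t(\E\bar X_t-c)$. Together with \eqref{eq:S}, this gives the compactness in (c). Under diffusive scaling, Duhamel's formula for $S_s$ converges to the mild form of $\partial_ta=D\Delta a-ga^3$, which proves (c).

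The map $F(B)=2B/\sqrt{1+6gB^2}$ has the fixed point $(2g)^{-1/2}$, which attracts all of $(0,\infty)$. Let $B_t=\sqrt t\,\sup_{X_0}|\E\bar X_t(0)-c|$. Since $S_s$ is monotone, \eqref{eq:approx} and \eqref{eq:scalar} give $B_t\le F(B_{\lfloor t/4\rfloor})+o(1)$. This is the upper bound in (b).

For the lower bound, take $\bar X_0\equiv\lfloor Nu^\circ\rfloor/N$. For this initial state the recursion holds with equality up to $o(1)$. Its solution is bounded away from zero up to time $T_0$ by Lemma~\ref{lem:det}, and stays so by the argument for (H5). It therefore converges to $(2g)^{-1/2}$.
\end{proof}

\subsection{The central limit theorem}
We first identify the response of the stationary process. Let
\[
J_t(x,y)=(-1)^t\partial_xM_t(\bar U_0)(y).
\]
By Lemma~\ref{lem:sync}(a) and \eqref{eq:rates}, the amplitude $a_{\hat t}(\bar U_0)$ in \eqref{eq:link1} is $O(t^{-1/2-\delta})$ in $L^p$. The entries of $\partial S_{t-\hat t}(a_{\hat t})$ are those of $K_k^{t-\hat t}$ multiplied by $1+O(t|\mu_k|+t\max a_{\hat t}^2)$, the maximum being over $O(t^d)$ sites. Hence, in $L^2$,
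\begin{equation}\label{eq:statresp}
J_t(x,\cdot)=K_k^{t-\hat t}J_{\hat t}(x,\cdot)+O\big(t^{-\delta/2}q_t(\cdot-x)\big),\qquad t/5\le\hat t\le t/3.
\end{equation}
Summing over the second argument shows that $\sum_yJ_t(x,y)$ converges in $L^2$ to a bounded stationary field $Z_0(x)$, with error $O(t^{-\delta/2})$ for $t\ge T_0/2$. Now iterate \eqref{eq:statresp} from time $t\asymp L^2$ down to a time of order $L$, at which $J$ is concentrated on the scale $\sqrt L$. For $h\in C_c^\infty(\R^d)$ we obtain
\begin{equation}\label{eq:homog}
\sum_yJ_t(x,y)h(y/L)=Z_0(x)\,\big(e^{tL^{-2}D\Delta}h\big)(x/L)+o(1)
\end{equation}
in $L^2$, uniformly in $x$ and for $t/L^2$ in compact subsets of $(0,\infty)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(d)]
The errors in Lemma~\ref{lem:smooth} contribute variance $O(L^{-2})$, so we may replace $\bar X$ by $\bar U$. By the Cram\'er--Wold device it suffices to treat $Q=\sum_i\langle\zeta^L_{t_i},h_i\rangle$. Let $Q_s=\E[Q\mid\F_s]$, and put
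\[
H(r,\cdot)=\sum_i\mathbf 1_{\{r\le t_i\}}e^{(t_i-r)D\Delta}h_i,\qquad\gamma_s(z)=\sum_xZ_s(x)\nabla_{\omega_s(z)}\bar U_s(x),
\]
where $Z_s$ is the time shift of $Z_0$. By (H1),
\[
|\nabla_{\omega_s}Q_s|^2\lesssim L^{-2}(1+|s|/L^2)^{-d/2}.
\]
Thus the martingale increments satisfy Lyapunov's condition, and those with $s<-RL^2$ are negligible as $R\to\infty$. By \eqref{eq:homog}, with (H1) for domination,
\[
\nabla_{\omega_s(z)}Q_s=(-1)^sL^{-(d+2)/2}H(s/L^2,z/L)\gamma_s(z)+\mathrm{err}_s(z),
\]
where $\sum_{s,z}\E|\mathrm{err}_s(z)|^2\to0$.

For a function $F$ of a standard Gaussian vector $\omega$, and an independent copy $\omega'$, we have the identity (see \cite{Cha})
\[
\operatorname{Var}F=\int_0^1\E\big[\nabla F(\omega)\cdot\nabla F(\omega^r)\big]\,dr,\qquad\omega^r=r\omega+\sqrt{1-r^2}\,\omega'.
\]
Apply it to $\omega_s$, conditionally on $\F_{s-1}$. Up to $o(1)$ in $L^1$, the sum of the conditional variances of the increments is
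\[
L^{-d-2}\sum_{s,z}H(s/L^2,z/L)^2\,V_s(z),\qquad V_s(z)=\int_0^1\E\big[\gamma_s(z)\cdot\gamma_s^r(z)\mid\F_{s-1}\big]\,dr.
\]
Here $\gamma_s^r$ is $\gamma_s$ evaluated at $\omega_s^r$. The field $V$ is a bounded stationary function of i.i.d.\ variables. By the ergodic theorem the sum converges to $\sigma^2\iint H^2$, where $\sigma^2=\E V_0(0)$. The martingale central limit theorem \cite[Corollary 3.1]{HH} gives convergence to a normal law with this variance, which agrees with the stated covariance.

It remains to show that $\sigma>0$. The Ornstein--Uhlenbeck semigroup is positive semidefinite and preserves constants, so $\sigma\ge|\E\gamma_0(0)|$. We have $\bar U=c+O(\eps)$ in $L^p$, by \eqref{eq:mart} and (H1). By \eqref{eq:rates} and Lemma~\ref{lem:det}, $|c-u_*(\beta_c)|\lesssim T_0^{-1/2-\delta}$ and $|\mu(\beta_c)|\lesssim T_0^{-1-\delta}$. At $t=\lfloor T_0\rfloor$ and for small $\eps$, the normal form in the appendix therefore gives $\sum_yJ_t(x,y)=1+O(T_0^{-\delta})$ in $L^2$. Hence $\|Z_0(x)-1\|_2\lesssim T_0^{-\delta/2}$. By stationarity, \eqref{eq:Phi} and \eqref{eq:nondeg},
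\[
\mathbf n\cdot\E\gamma_0(0)\ge\eps/C-C\eps T_0^{-\delta/2}>0.\qedhere
\]
\end{proof}

\section{Applications}\label{sec:examples}

The iterates in (II) shrink to a point whenever $f\circ f$ has only one fixed point in $[0,1]$ \cite{Cop}. This property persists at the bifurcation under small smooth perturbations, since a fixed iterate maps $[0,1]$ into a small interval on which $g_0>0$ forces convergence.

\begin{example}[Overcompensating populations]
Let $\psi_\beta(u)=\eta+\beta u(1-u)$ near $[0,1]$, where $0<\eta<\frac14$ represents immigration, and extend $\psi_\beta$ to $\R$ as in (I). The quadratic map doubles its period transversally at the root $\beta_0\in(2,3)$ of $(\beta-1)^2+4\beta\eta=4$. At that point it has no two-cycle, and $g_0=\beta_0^2$. So (II) holds for all small $\nu$. Theorem~\ref{thm:main} then describes the critical point of a lattice of logistic populations with demographic noise. This rule is neither monotone nor symmetric under $u\mapsto1-u$, $f\mapsto1-f$.
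\end{example}

\begin{example}[Threshold rules]
Let $0<\eta<\frac12$, $b\in\R$ and $u_*=\eta+(1-2\eta)\mathsf N(b)$, and take
\[
f_\beta(u)=\eta+(1-2\eta)\,\mathsf N\big(b-\beta(u-u_*)\big).
\]
This is a Gaussian smoothing of a steeper rule of the same form, so (I) holds. It is decreasing with negative Schwarzian derivative. Hence $g_0>0$, and by the minimum principle \cite{Sin} there is no two-cycle when $f'(u_*)=-1$. Theorem~\ref{thm:main} applies for every $b$. When $b=0$, the rule $1-f_\beta$ is a noisy majority rule, and Corollary~\ref{cor:sym} applies to it.
\end{example}

\begin{example}[Noisy coupled map lattices]
After Lemma~\ref{lem:smooth}, the analysis of $U$ uses only the properties listed there. Let $f_\beta:\R\to[0,1]$ have bounded, jointly continuous derivatives and satisfy (II). Then the conclusions of Theorem~\ref{thm:main} hold for
\[
U_{t+1}=f_\beta(KU_t)+\eps\,\omega_{t+1}
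\]
at every sufficiently small fixed $\eps>0$. Noisy lattices of this general kind were simulated in two dimensions in \cite{NMH}.
\end{example}

\appendix
\section{The deterministic model}

Let $\Pi_s$ be a product of $s$ kernels, each equal to $K$ or to some $K_k$. Fourier inversion, with the contour shifted by $O(\lambda/\sqrt s)$, gives the standard bounds
\begin{equation}\label{eq:heat}
|\nabla^i\Pi_s(x)|\le C_\lambda s^{-(d+i)/2}e^{-\lambda|x|/\sqrt s},\qquad i=0,1.
\end{equation}

We first justify \eqref{eq:S}. The map $S_1$ is monotone on small fields, so the first bound follows by comparison with constants. The third follows from $0\le1+\mu_k-3g_kv^2\le1+\mu_k$. For the second, use Duhamel's formula on $[s/2,s]$, place one difference on the kernel, and induct on $i$. Variation of constants gives $\|\partial^2S_s\|\lesssim sT^{-1/2}$ and $\|\partial^3S_s\|\lesssim s+s^2/T$.

\begin{lemma}\label{lem:det}
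There is $A_*$ such that, for all large $k_0$ and all $\beta\in I$, the recursion $u_{t+1}=f_\beta(Ku_t)$ satisfies $\mathbf H(T_0)$ with constant $A_*$, and with $t^{1/2}$ in place of $t^{1/2+\kappa}$ in {\rm(H2)}. It satisfies {\rm(H5)} with constant $A_*$ whenever $t\le T_0$ and $t|\mu(\beta)|\le1$. With $\tau=\tau_{k_0}$, its coefficients satisfy, as $k_0\to\infty$,
\begin{gather*}
c_{k_0}=u_*(\beta)+O(1/\tau),\qquad\mu_{k_0}=(1+o(1))\mu(\beta)+O(\tau^{-2}),\\
D_{k_0}=D_0+o(1),\qquad g_{k_0}=g_0+o(1).
\end{gather*}
\end{lemma}

\begin{proof}
No constant in this proof depends on $A$. Write $\mu=\mu(\beta)$. A local quadratic change of variable $\phi$, with $\phi(u_*(\beta))=0$ and $\phi'(u_*(\beta))=1$, conjugates $f_\beta$ to
\[
w\mapsto-(w+\mu w-g_\beta w^3)+O(w^4),
\]
where $g_\beta\to g_0$ as $\beta\to\beta_0$. Averaging by $K$ preserves intervals. So, by (II), all values of $u_t$ enter the domain of $\phi$ within a bounded time, for all $\beta$ near $\beta_0$. When $\mu\le0$ they then converge to $u_*(\beta)$.

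For $\beta\in I$ and $t\le T_0$ we have $(1+\mu)^t\le2$. The same comparison shows that $z_t=(-1)^t\phi(u_t)$ is $O(t^{-1/2})$, which gives (H3). The scalar recursion started from $u^\circ$ gives (H5).

A smooth function commutes with $K$ up to terms quadratic in differences. Hence
\[
z_{t+1}=K(z_t+\mu z_t-g_\beta z_t^3)+\mathcal R_t(z_t).
\]
Here $\mathcal R_t$ is a finite sum of smooth local functions, each multiplied either by four values of $z$ or by two differences $\nabla z$. Duhamel's formula over $s\le t/2$ steps, with \eqref{eq:heat}, gives
\[
\|\nabla z_t\|_\infty\lesssim(st)^{-1/2}+s^{1/2}\Big(t^{-3/2}+\max_{t-s\le r<t}\|\nabla z_r\|_\infty^2\Big).
\]
Taking $s\asymp\sqrt t$ gives $\|\nabla z_t\|_\infty\lesssim t^{-3/4}$. Taking $s\asymp t$ then gives $\|\nabla z_t\|_\infty\lesssim1/t$. It follows that
\[
|z_{t+j}(y)-z_t(0)|\lesssim(\sqrt j+|y|)/t+jt^{\theta-3/2},
\]
which implies (H4).

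The derivative $J_t=\partial_xz_t$ satisfies
\[
J_{t+1}=K\big((1+\mu-3g_\beta z_t^2)J_t\big)+O\big(t^{-3/2}|J_t|+t^{-1}|\nabla J_t|\big),
\]
with local maxima in the error term. The first part has a nonnegative propagator, bounded by $2K^{t-s}$. Fix $\lambda$. Let $Y(t)$ and $Y'(t)$ be the least constants bounding $|J_s|$ and $\sqrt s\,|\nabla J_s|$ by multiples of $s^{-d/2}e^{-\lambda|\cdot-x|/\sqrt s}$, for $s\le t$. Use Duhamel's formula with this propagator for $J$, and with $(1+\mu)K$ on $[t/2,t]$ for $\nabla J$. We get
\[
Y(t)\lesssim1+\sum_{s<t}s^{-3/2}\{Y(s)+Y'(s)\},\qquad Y'(t)\lesssim Y(t),
\]
after absorbing a term of relative size $t^{-1/2}$ in the second inequality. By Gronwall's inequality both are bounded, which gives (H1).

The second derivative solves the same linear equation with a source. In terms of the two first derivatives $J$ and $J'$, the source is at most a constant times
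\[
t^{-1/2}\big(|J|+\sqrt t\,|\nabla J|\big)\big(|J'|+\sqrt t\,|\nabla J'|\big).
\]
Taking $\lambda=2$ accommodates the weight in (H2). The same argument then bounds the second derivative by $C\sqrt t\,q_t$.

Finally, $z_{\tau+1}-z_\tau=O(\tau^{-3/2})$ along the orbit of $u^\circ$, so $c_{k_0}=u_*(\beta)+O(1/\tau)$. The orbit of $c_{k_0}$ stays within $O(1/\tau)$ of the fixed point for $\tau$ steps, and $\tau|\mu|=o(1)$. The normal form therefore gives
\[
\M'(0)=(1+\mu)^\tau(1+O(1/\tau)),\qquad\M'''(0)=-6g_0\tau(1+o(1)).
\]
Since $\partial\M(0)=\M'(0)K^\tau$, the remaining assertions follow.
\end{proof}

\end{document}
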